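\documentclass[leqno]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}_{0}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\title{$C^{1,\alpha}$ Partial Regularity for Nonlocal Minimal Surfaces With Rough Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider sets minimizing a nonlocal perimeter whose kernel is even and comparable to $|z|^{-n-s}$, but only measurable. We show that they have locally finite perimeter, and that their boundaries are $C^{1,\alpha}$ outside a closed set of dimension strictly less than $n-2-s$, which is empty in the plane. The result applies to isoperimetric sets for every anisotropic fractional perimeter.
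\end{abstract}

\section{Introduction}

This paper concerns the nonlocal minimal surfaces introduced in \cite{CRS}. Fix $n\geq 2$ and $s\in(0,1)$. The nonlocal perimeter of a measurable set $E\subset\RR^{n}$ in a ball $B$ is
\begin{equation}\label{per}
 P(E,B)=\frac12\iint_{\{x\in B\text{ or }y\in B\}}|\chi_{E}(x)-\chi_{E}(y)|K(x-y)\,dx\,dy .
\end{equation}
Of the kernel we ask only that it be measurable and satisfy
\begin{equation}\label{ker}
 K(z)=K(-z),\qquad \frac{\lambda}{|z|^{n+s}}\leq K(z)\leq\frac{\Lambda}{|z|^{n+s}}
\end{equation}
for some $0<\lambda\leq\Lambda$. We write $\cK$ for this class. It contains the model kernel $|z|^{-n-s}$, as well as the anisotropic kernels $\|z\|^{-n-s}$ of \cite{L}, where $\|\cdot\|$ is any norm.

Given $\mu\geq0$, we call $E$ a \emph{$\mu$-minimizer} in $B$ if $P(E,B)<\infty$ and
\begin{equation}\label{min}
 P(E,B)\leq P(F,B)+\mu|E\triangle F|\qquad\text{whenever }F\setminus B=E\setminus B .
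\end{equation}
The parameter $\mu$ allows for a bounded prescribed curvature. An \emph{entire minimizer} is a set which is a $0$-minimizer in every ball.

For the model kernel the regularity theory is well developed. Caffarelli, Roquejoffre and Savin \cite{CRS} proved that flat minimizers are $C^{1,\alpha}$ and that the singular set has dimension at most $n-2$. Savin and Valdinoci \cite{SV} lowered this to $n-3$. Almost minimizers are treated in \cite{CG}, and higher regularity in \cite{BFV}.

These arguments use much more than \eqref{ker}. The dimension estimates rest on a monotonicity formula, derived from the extension problem for the fractional Laplacian. The flatness theorem linearizes the equation about a hyperplane, which amounts to restricting $K$ to that hyperplane. This can be done for regular anisotropic kernels (see \cite{DSV} for the related problem of phase transitions), but not for measurable ones.

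The closest earlier work on general kernels is that of Cinti, Serra and Valdinoci \cite{CSV}. They prove a perimeter bound, and flatness of entire solutions in the plane, for stable sets and in particular for minimizers. In addition to \eqref{ker}, they assume bounds of the type
\begin{equation}\label{smoothker}
 |z||\nabla K(z)|+|z|^{2}|D^{2}K(z)|\leq C|z|^{-n-s},
\end{equation}
which are used to estimate the change of energy under a deformation. Condition \eqref{smoothker} already fails when $\|\cdot\|$ is a crystalline norm. To our knowledge, neither finiteness of the perimeter nor regularity near flat points has been proved under \eqref{ker} alone, and we know of no estimate like \eqref{cover} below even for smooth anisotropic kernels.

We obtain a partial regularity theory for the whole class $\cK$. There are two stages, the first of which concerns entire minimizers. Constants are called \emph{universal} if they depend only on $n,s,\lambda$ and $\Lambda$.

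\begin{thm}\label{thm1}
Let $K\in\cK$ and let $E$ be an entire minimizer. Then its classical perimeter satisfies $\Per(E,B_{R}(x))\leq CR^{n-1}$ for every ball, with $C$ universal. If $n=2$, then up to a null set $E$ is a half-plane, the empty set, or $\RR^{2}$.
\end{thm}

The plan comes from Kriventsov's $C^{1,\alpha}$ estimate for fully nonlinear equations with rough kernels \cite{K}, which rests on two observations. First, incremental quotients need not be bounded. They need only be integrable against the tail of the kernel, and this can be extracted from a weak estimate by scaling. Second, the exterior data is of lower order with respect to scaling, so extra hypotheses on it can be removed afterwards by perturbation.

For a set, the quotients $|h|^{-1}(\chi_{E}(\cdot+h)-\chi_{E})$ are unbounded, and their integrability is the perimeter bound itself. As in \cite{SV,CSV}, we compare $E$ with a deformation which is locally a translation. By averaging over a family of translates, we make the increments fall on $\chi_{E}$ rather than on $K$. The resulting error is a weighted integral of increments at all scales. It is quadratic, like the quantity being estimated, but it can be absorbed using the singularity of the kernel. This is done in Section 3.

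The second stage allows arbitrary exterior data and gives our main result.

\begin{thm}\label{thm2}
There are universal $\alpha,\beta>0$ such that the following holds. Let $K\in\cK$ and let $E$ be a $\mu$-minimizer in $B_{1}$. Then
\begin{equation}\label{area}
 \cH^{n-1}(\partial E\cap B_{1/2})\leq C,
\end{equation}
and $\partial E\cap B_{1}$ is a $C^{1,\alpha}$ hypersurface outside a relatively closed set $\Sigma$. If $n=2$, then $\Sigma$ is empty. If $n\geq3$, then for every $r\in(0,1)$
\begin{equation}\label{cover}
 \Sigma\cap B_{1/2}\ \text{ can be covered by }\ Cr^{-(n-2-s-\beta)}\ \text{ balls of radius }r .
\end{equation}
In particular $\cH^{n-2-s}(\Sigma)=0$. The constant $C$ depends only on $n,s,\lambda,\Lambda$ and $\mu$.
\end{thm}

The local analogue is the theorem of Schoen, Simon and Almgren \cite{SSA} for elliptic parametric integrands, where there is likewise no monotonicity formula. There the singular set is $\cH^{n-3}$-null, which is formally the case $s=1$.

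The proof needs a flatness theorem, given in Section 4. We do not linearize about a hyperplane. Instead we show by doubling variables that a flat boundary is a Lipschitz graph, and then apply a De Giorgi--Nash estimate to its incremental quotients. In Section 5 we count the balls in which $E$ is not flat, passing to entire minimizers by compactness; this form of the perturbative step is due to Serra \cite{S} in the setting of \cite{K}. Section 6 contains two applications.

Some questions remain. For the model kernel the bound $n-3$ of \cite{SV} is better than \eqref{cover}, and we do not know whether it holds throughout $\cK$. Also, our constants are not uniform as $s\rightarrow1$.

\section{Preliminaries}

Below, $c$ and $C$ are positive universal constants unless stated otherwise. We write $x=(x',x_{n})$, and $B'_{r}$ is a ball in $\RR^{n-1}$.

\subsection{Nonlocal Perimeters}

By $\partial E$ we mean the set of $x$ such that $0<|E\cap B_{r}(x)|<|B_{r}|$ for all $r>0$. After a modification on a null set, we always assume that $E$ is Borel and that $\partial E$ is its topological boundary.

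Set $L(A,A')=\int_{A}\int_{A'}K(x-y)\,dx\,dy$. If $E$ is a $\mu$-minimizer in $B$, then so is $E^{c}$, and both are $\mu$-minimizers in any smaller ball. Taking $F=E\setminus A$ in \eqref{min} gives
\begin{equation}\label{oneside}
 L(A,E^{c})\leq L(A,E\setminus A)+\mu|A|\qquad\text{for all }A\subset E\cap B .
\end{equation}

\begin{defn}
$E$ is \emph{$\eps$-flat} in $B_{r}(x)$ if for some unit vector $e$
\[
 \{y\in B_{r}(x):(y-x)\cdot e<-\eps r\}\subset E\cap B_{r}(x)\subset\{y:(y-x)\cdot e\leq\eps r\}.
\]
\end{defn}

\subsection{Scaling and Localization}

The class $\cK$ is invariant under rotations. If $E$ is a $\mu$-minimizer in $B_{r}(x)$, then $(E-x)/r$ is a $\mu r^{s}$-minimizer in $B_{1}$ for the kernel $r^{n+s}K(rz)\in\cK$.

\begin{lem}\label{glue}
Let $E$ be a $\mu$-minimizer in $B_{r}$, and let $\tilde E$ agree with $E$ in $B_{2r}$. Then $\tilde E$ is a $(\mu+Cr^{-s})$-minimizer in $B_{r}$.
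\end{lem}

\begin{proof}
Modify $E$ and $\tilde E$ in the same way on a set $A\subset B_{r}$. The two changes of energy differ only through pairs in $A\times B_{2r}^{c}$, hence by at most $2L(A,B_{2r}^{c})\leq Cr^{-s}|A|$.
\end{proof}

\subsection{Density and Compactness}

The next two lemmas follow \cite{CRS}. We include the proofs to show that only \eqref{ker} is used.

\begin{lem}\label{density}
There is a universal $\mu_{0}>0$ such that if $E$ is a $\mu$-minimizer in $B_{r}(x)$ and $\mu r^{s}\leq\mu_{0}$, then $P(E,B_{r}(x))\leq Cr^{n-s}$. If also $x\in\partial E$, then $E\cap B_{r}(x)$ and $B_{r}(x)\setminus E$ both have measure at least $cr^{n}$.
\end{lem}

\begin{proof}
Take $B_{r}(x)=B_{1}$. By \eqref{oneside}, $L(E\cap B_{1},E^{c})\leq L(B_{1},B_{1}^{c})+\mu|B_{1}|$. The same holds for $E^{c}$, which gives the first claim.

Let $A=E\cap B_{\rho}$ and $V(\rho)=|A|$ for $\rho\leq1$. For every $y$ we have $\int_{A^{c}}|y-z|^{-n-s}dz\geq c|A|^{-s/n}$. Together with \eqref{oneside}, this gives
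\[
 cV(\rho)^{1-s/n}\leq L(A,A^{c})\leq2L(A,B_{\rho}^{c})+\mu V(\rho)\leq C\int_{A}(\rho-|y|)^{-s}dy+\mu V(\rho).
\]
The last term can be absorbed if $\mu_{0}$ is small. Integrating in $\rho$, we get $\int_{0}^{t}V^{1-s/n}\leq CV(t)$ for $t\leq1$. With $t_{k}=\frac12+2^{-k-1}$, it follows that $V(t_{k+1})\leq(C2^{k}V(t_{k}))^{n/(n-s)}$. If $V(1)$ is below a universal constant, this forces $V(1/2)=0$, so $0\notin\partial E$. The same argument applies to $E^{c}$.
\end{proof}

\begin{lem}\label{compact}
Let $E_{j}$ be $\mu_{j}$-minimizers in $B_{R_{j}}$ for kernels $K_{j}\in\cK$, where $\mu_{j}\rightarrow0$ and $R_{j}\rightarrow\infty$. Along a subsequence, $\chi_{E_{j}}\rightarrow\chi_{E}$ in $L^{1}_{loc}$, where $E$ is an entire minimizer for some $K\in\cK$. Moreover:
\begin{itemize}
 \item[(i)] if $x_{j}\in\partial E_{j}$ and $x_{j}\rightarrow x$, then $x\in\partial E$;
 \item[(ii)] every compact subset of the interior of $E$ lies in $E_{j}$ for large $j$, and likewise for the complements.
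\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{density}, $\chi_{E_{j}}$ is locally bounded in $W^{s,1}$. We may therefore assume that it converges almost everywhere, and that $|z|^{n+s}K_{j}\rightarrow|z|^{n+s}K$ weakly-$*$ in $L^{\infty}$. Then $\iint g_{j}K_{j}\rightarrow\iint gK$ whenever $g_{j}(x,y)\rightarrow g(x,y)$ almost everywhere, with a majorant integrable against $|x-y|^{-n-s}$.

Write $P_{j}$ for the perimeter with kernel $K_{j}$, and fix a ball $B$. Restricting to $|x-y|>\delta$ and letting $\delta\rightarrow0$, we find $P(E,B)\leq\liminf P_{j}(E_{j},B)<\infty$. Let $F\setminus B=E\setminus B$ with $P(F,B)<\infty$, and put $F_{j}=(F\cap B)\cup(E_{j}\setminus B)$. As $|x-y|^{-n-s}$ is integrable on $B\times B^{c}$, we have $P_{j}(F_{j},B)\rightarrow P(F,B)$. Hence $P(E,B)\leq P(F,B)$.

Part (i) follows from the density estimate. By (i), a small closed ball in the interior of $E$ misses $\partial E_{j}$ for large $j$, so it lies in $E_{j}$ or in $E_{j}^{c}$. Convergence in $L^{1}$ excludes the latter, which gives (ii).
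\end{proof}

\subsection{Linear Equations}

We will use the nonlocal De Giorgi--Nash theorem in the following form; see \cite{Kas}, and \cite{Coz} for the version with a right-hand side.

\begin{thm}\label{DGN}
Let $d\geq1$ and $\sigma\in(0,2)$, and let $k(x,y)=k(y,x)$ be measurable with $C_{0}^{-1}\leq|x-y|^{d+\sigma}k(x,y)\leq C_{0}$. Suppose $w$ is bounded and Lipschitz on $\RR^{d}$, and that
\[
 \iint(w(x)-w(y))(\zeta(x)-\zeta(y))k(x,y)\,dx\,dy=\int g\zeta
\]
for all Lipschitz $\zeta$ with compact support in $B_{1}$. Then
\[
 \|w\|_{C^{0,\alpha_{0}}(B_{1/2})}\leq C\left(\|w\|_{L^{\infty}(\RR^{d})}+\|g\|_{L^{\infty}(B_{1})}\right),
\]
where $\alpha_{0}\in(0,1)$ and $C$ depend only on $d,\sigma$ and $C_{0}$.
\end{thm}

\section{The Estimate for Entire Minimizers}

In this section $E$ is an entire minimizer with $\partial E\neq\emptyset$, and $u=\chi_{E}$. We set
\[
 d(x)=\dist(x,\partial E),\qquad N_{t}=\{d<t\},\qquad w_{h}(x)=u(x+h)-u(x).
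\]
Note that $w_{h}(x)=0$ if $d(x)>|h|$. The interaction between the positive and negative parts of $w_{h}$ is
\[
 J(h)=\int_{B_{2}}\int_{B_{2}}w_{h}^{+}(x)w_{h}^{-}(y)K(x-y)\,dx\,dy .
\]
Theorem \ref{thm1} will follow from this more precise statement.

\begin{thm}\label{entire}
For all $x\in\RR^{n}$, $r,\tau>0$ and $|h|\leq1$,
\begin{equation}\label{entirec}
 |N_{\tau r}\cap B_{r}(x)|\leq C\tau r^{n}\qquad\text{and}\qquad J(h)\leq C|h|^{2}.
\end{equation}
\end{thm}

We need two lemmas. The first gives a weak form of the first estimate; it is a self-improvement of the kind found in \cite{KZ}. The second bounds $J$ by a weighted integral of increments.

\begin{lem}\label{start}
There is a universal $\gamma\in(s,1)$ such that $|N_{\tau r}\cap B_{r}(x)|\leq C\tau^{\gamma}r^{n}$ for all $x,r,\tau$.
\end{lem}

\begin{proof}
Lemma \ref{density} shows that
\begin{equation}\label{opposite}
 \int_{B_{2t}}|w_{h}(y)|\,dh\geq ct^{n}\qquad\text{for }y\in N_{t}.
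\end{equation}
Thus $\int|u(y)-u(z)|K(y-z)\,dz\geq c\,d(y)^{-s}$, and the energy bound gives $\int_{B_{r}(x)}d^{-s}\leq Cr^{n-s}$ for every ball.

For $t\leq1$ let $\Phi(t)=\int_{N_{t}}d^{-s}e^{-|y|}dy$, so that $\Phi(1)\leq C$. Take a maximal $t$-separated set $\{x_{i}\}\subset\partial E$. The balls $B_{2t}(x_{i})$ cover $N_{t}$, while the balls $B_{t/2}(x_{i})$ are disjoint and lie in $N_{t}$. Hence for any $\theta\in(0,1)$
\[
 \Phi(t)\leq C\sum_{i}e^{-|x_{i}|}t^{n-s}\leq C_{1}t^{-s}\int_{N_{t}}e^{-|y|}dy\leq C_{1}\big(\Phi(t)-\Phi(\theta t)\big)+C_{1}\theta^{s}\Phi(t).
\]
Choosing $C_{1}\theta^{s}\leq1/2$, we get $\Phi(\theta t)\leq(1-\frac{1}{2C_{1}})\Phi(t)$. Therefore $\Phi(t)\leq Ct^{\gamma-s}$ for some $\gamma\in(s,1)$, and $|N_{t}\cap B_{1}|\leq Ct^{s}\Phi(t)\leq Ct^{\gamma}$. The general case follows by translation and scaling, the case $\tau>1$ being trivial.
\end{proof}

\begin{lem}\label{translate}
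Let $0<|h|=\tau\leq1$. For a universal $C_{0}$, and with $N=N_{C_{0}\tau\min\{|x-y|,1\}}$ inside the integral,
\begin{equation}\label{translatec}
 J(h)\leq C\tau^{2}+C\iint_{\{x\in B_{6}\text{ or }y\in B_{6}\}}\frac{\chi_{N}(x)\big(\chi_{N}(y)+\tau\big)}{|x-y|^{n+s}}\,dx\,dy .
\end{equation}
\end{lem}

\begin{proof}
Write $h=\tau e$. Let $\eta=\tau\eta_{0}$, where $\eta_{0}\in C_{c}^{\infty}(B_{4})$, $0\leq\eta_{0}\leq1$ and $\eta_{0}=1$ on $B_{3}$. For $|t|\leq1$ set
\[
 E_{t}=\{x:x+te\in E\},\qquad F_{t}^{\pm}=\{x:x+(t\pm\eta(x))e\in E\}.
\]
Each $E_{t}$ is an entire minimizer, and $F_{t}^{\pm}$ agrees with it outside $B_{4}$. All perimeters below are taken in $B_{4}$. For $F=F^{\pm}_{t}$ we have the identity
\[
 P(E_{t}\cup F)+P(E_{t}\cap F)+2L(E_{t}\setminus F,F\setminus E_{t})=P(E_{t})+P(F),
\]
which is checked pointwise on the integrands. By minimality, $2L(E_{t}\setminus F,F\setminus E_{t})\leq P(F)-P(E_{t})$. In $B_{3}$ we have $\chi_{F_{t}^{+}}-\chi_{E_{t}}=w_{h}(\cdot+te)$, and $B_{2}-te\subset B_{3}$. Therefore
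\[
 2J(h)\leq P(F_{t}^{+})+P(F_{t}^{-})-2P(E_{t}).
\]
Integrate this against a fixed $\phi\in C_{c}^{\infty}(-1,1)$ with $\phi\geq0$ and $\int\phi=1$. As $P(E_{t})\leq C$, we may exchange the order of integration to get
\begin{equation}\label{Delta}
 4J(h)\leq\iint_{\{x\in B_{4}\text{ or }y\in B_{4}\}}\Delta(x,y)K(x-y)\,dx\,dy .
\end{equation}
To describe $\Delta$, fix $x,y$ and put
\[
 f(t)=u(x+te),\quad g(t)=u(y+te),\quad a=\eta(x)-\eta(y),\quad b=\eta(y),\quad\rho_{a}(t)=|f(t+a)-g(t)| .
\]
After shifting $t$ by $\pm b$,
\begin{align*}
 \Delta&=\int\phi(t-b)\rho_{a}+\phi(t+b)\rho_{-a}-2\phi(t)\rho_{0}\,dt\\
 &=\int\phi\,(\rho_{a}+\rho_{-a}-2\rho_{0})+\int\phi_{-}(\rho_{a}-\rho_{0})+\int\phi_{+}(\rho_{-a}-\rho_{0})+\int(\phi_{+}+\phi_{-})\rho_{0},
\end{align*}
where $\phi_{\pm}=\phi(\cdot\pm b)-\phi$. These functions are supported in $[-2,2]$, with $|\phi_{\pm}|\leq C\tau$ and $|\phi_{+}+\phi_{-}|\leq C\tau^{2}$.

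Write $\delta_{a}f=f(\cdot+a)-f$. Since $f$ and $g$ take only the values $0$ and $1$, we have $\rho_{a}=g+(1-2g)f(\cdot+a)$. So $|\rho_{\pm a}-\rho_{0}|\leq|\delta_{\pm a}f|$, and summation by parts gives
\[
 \int\phi\,(\rho_{a}+\rho_{-a}-2\rho_{0})=-\int\delta_{a}\big(\phi(1-2g)\big)\,\delta_{a}f\leq C\int_{-2}^{2}\big(|\delta_{a}g|+|a|\big)|\delta_{a}f|\,dt .
\]
Now $|a|\leq\tau\min\{C|x-y|,1\}$. If $C_{0}$ is large, then $|\delta_{\pm a}f(t)|\leq\chi_{N}(x+te)$ and $|\delta_{a}g(t)|\leq\chi_{N}(y+te)$. Hence
\[
 \Delta\leq C\int_{-2}^{2}\chi_{N}(x+te)\big(\chi_{N}(y+te)+\tau\big)+\tau^{2}|u(x+te)-u(y+te)|\,dt .
\]
Insert this in \eqref{Delta}, use \eqref{ker}, and translate $x$ and $y$ by $te$, which does not change $N$.  The last term contributes at most $C\tau^{2}P(E,B_{6})\leq C\tau^{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entire}]
For $\eps\in(0,1)$ let $\omega(\tau)=\tau+\eps\tau^{\gamma}$. Let $M\geq1$ be the least number such that
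\[
 |N_{\tau r}\cap B_{r}(x)|\leq M\omega(\tau)r^{n}\qquad\text{for all }x,r,\tau .
\]
It is finite by Lemma \ref{start}, and it does not change when $E$ is translated or dilated. We will bound it independently of $\eps$. Note that $\omega(r\tau)\leq r^{\gamma}\omega(\tau)$ for $r\leq1$, and that $\omega(C\tau)\leq C\omega(\tau)$ for $C\geq1$.

Let $|h|=\tau\leq1$, and split the integral in \eqref{translatec} into dyadic regions $r/2<|x-y|\leq r$. For $r\leq1$, the region contributes at most
\[
 Cr^{-n-s}\,|N_{C_{0}\tau r}\cap B_{7}|\,\sup_{x}\big(|N_{C_{0}\tau r}\cap B_{r}(x)|+\tau r^{n}\big)\leq CM^{2}\omega(\tau)^{2}r^{\gamma-s}.
\]
For $r\geq2$, one variable lies in $B_{6}$ and the other in $B_{4r}$. We have $|N_{C_{0}\tau}\cap B_{6}|\leq CM\omega(\tau)$ and $|N_{C_{0}\tau}\cap B_{4r}|\leq CM\omega(\tau)r^{n}$, so the contribution is at most $CM^{2}\omega(\tau)^{2}r^{-s}$. Both series converge, and so
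\begin{equation}\label{JM}
 J(h)\leq CM^{2}\omega(|h|)^{2}.
\end{equation}

Next, let $\rho\leq1/\sqrt n$, and let $Q$ range over the cubes of a grid of side $\rho$ which meet $B_{1}$. There are at most $C\rho^{-n}$ of them, and all lie in $B_{2}$. Put $m_{Q}=\min\{\int_{Q}w_{h}^{+},\int_{Q}w_{h}^{-}\}$. The lower bound in \eqref{ker} gives $\sum m_{Q}^{2}\leq C\rho^{n+s}J(h)$. Also $|\int_{Q}w_{h}|\leq|(Q+h)\triangle Q|\leq C|h|\rho^{n-1}$. By the Cauchy--Schwarz inequality and \eqref{JM},
\[
 \int_{B_{1}}|w_{h}|\leq\sum_{Q}\Big(2m_{Q}+\Big|\int_{Q}w_{h}\Big|\Big)\leq C\rho^{s/2}M\omega(|h|)+\frac{C|h|}{\rho}.
\]
Integrate this over $|h|<2\tau$ and use \eqref{opposite}. For $\tau\leq1/2$ we obtain
\[
 |N_{\tau}\cap B_{1}|\leq\big(C\rho^{s/2}M+C/\rho\big)\omega(\tau),
\]
and for $\tau>1/2$ this is trivial. The same bound holds for all translates and dilates of $E$, so $M\leq C\rho^{s/2}M+C/\rho$. Fixing $\rho$ small gives $M\leq C$. Now let $\eps\rightarrow0$, both in the definition of $M$ and in \eqref{JM}.
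\end{proof}

The first estimate in \eqref{entirec} gives $\int_{B_{R}(x)}|w_{h}|\leq C|h|R^{n-1}$. Thus $u\in BV_{loc}$, with the perimeter bound of Theorem \ref{thm1}. To make use of the second estimate, we define for an open ball $B$
\[
 \Theta(B)=\int_{S^{n-1}}(\partial_{e}u)^{+}(B)\,(\partial_{e}u)^{-}(B)\,de .
\]
Here $(\partial_{e}u)^{\pm}(B)=\sup\{\mp\int u\,\partial_{e}\zeta:\zeta\in C_{c}^{\infty}(B),\ 0\leq\zeta\leq1\}$. This formula shows that $\Theta(B)$ is lower semicontinuous under $L^{1}$ convergence, and that
\begin{equation}\label{liminf}
 (\partial_{e}u)^{\pm}(B)\leq\liminf_{\tau\rightarrow0^{+}}\frac1\tau\int_{B}w_{\tau e}^{\pm}.
\end{equation}

\begin{lem}\label{theta}
For every $\eps>0$ there is $\delta=\delta(\eps,n,s,\lambda,\Lambda)>0$ such that if $x\in\partial E$ and $\Theta(B_{2r}(x))\leq\delta r^{2n-2}$, then $E$ is $\eps$-flat in $B_{r}(x)$.
\end{lem}

\begin{proof}
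If not, rescale to find entire minimizers $E_{j}$ with $0\in\partial E_{j}$ which are not $\eps$-flat in $B_{1}$, and for which $\Theta(B_{2})\rightarrow0$. The limit $E$ given by Lemma \ref{compact} has $0\in\partial E$ and $\Theta(B_{2})=0$.

Consider the vectors $\int\zeta\,dDu$, with $0\leq\zeta\in C_{c}^{\infty}(B_{2})$. Suppose two nonzero ones were not positive multiples of each other. Then for an open set of $e$ their products with $e$ would have opposite signs, giving $\Theta(B_{2})>0$. So $Du$ has constant direction in $B_{2}$, and $E$ agrees there with a half-space whose boundary contains $0$. By Lemma \ref{compact}(ii), $E_{j}$ is $\eps$-flat in $B_{1}$ for large $j$, a contradiction.
\end{proof}

\begin{cor}\label{count}
Let $\eps>0$ and $r_{k}=2^{-k}$. For each $k\geq2$, let $X_{k}\subset\partial E\cap\bar B_{1}$ be a set of points at mutual distance at least $8r_{k}$, such that $E$ is not $\eps$-flat in $B_{2r_{k}}(x)$ for any $x\in X_{k}$. Then
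\[
 \sum_{k\geq2}r_{k}^{\,n-2-s}\,\#X_{k}\leq C(\eps,n,s,\lambda,\Lambda).
\]
\end{cor}

\begin{proof}
For each $k$ the balls $B_{4r_{k}}(x)$, $x\in X_{k}$, are disjoint and lie in $B_{2}$. Summing a geometric series,
\[
 \sum_{k}\sum_{x\in X_{k}}r_{k}^{-n-s}\chi_{B_{4r_{k}}(x)}(y)\chi_{B_{4r_{k}}(x)}(z)\leq CK(y-z).
\]
Multiply by $\tau^{-2}w_{\tau e}^{+}(y)w_{\tau e}^{-}(z)$ and integrate over $B_{2}\times B_{2}$. By \eqref{entirec}, the right side is then at most $C$. Let $\tau\rightarrow0$ using \eqref{liminf} and Fatou's lemma, and integrate in $e$:
\[
 \sum_{k}\sum_{x\in X_{k}}r_{k}^{-n-s}\,\Theta(B_{4r_{k}}(x))\leq C .
\]
By Lemma \ref{theta}, each $\Theta(B_{4r_{k}}(x))$ is at least $\delta r_{k}^{2n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The theorem is trivial if $\partial E=\emptyset$, and otherwise the perimeter bound was proved above. Let $n=2$ and $\eps>0$, and choose $k$ so that $r_{k}^{-s}$ exceeds the constant in Corollary \ref{count}. Then $X_{k}$ cannot contain even one point. Applying this to translates and dilates of $E$, we see that $E$ is $\eps$-flat in every ball centered on $\partial E$. As $\eps$ is arbitrary, $E$ agrees with a half-plane in every such ball.
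\end{proof}

\section{Regularity of Flat Boundaries}

In this section we prove the following.

\begin{thm}\label{flat}
There are universal $\eps_{0},\alpha,c_{0}>0$ with the following property. If $E$ is a $1$-minimizer in $B_{1}$ which is $\eps_{0}$-flat in $B_{1}$, then after a rotation $E$ agrees in $B_{c_{0}}$, up to a null set, with $\{x_{n}<v(x')\}$, where $\|v\|_{C^{1,\alpha}(B'_{c_{0}})}\leq C$.
\end{thm}

We will use the truncated curvature
\[
 H_{\delta}[E](x)=\int_{\{|z'|>\delta\}}(\chi_{E^{c}}-\chi_{E})(x+z)K(z)\,dz ,
\]
which is continuous in $x$ because the truncated kernel is integrable. We also set
\[
 G(z',\tau)=2\int_{0}^{\tau}K(z',t)\,dt .
\]
Then $G(-z',-\tau)=-G(z',\tau)$. As a function of $\tau$, $G$ is increasing with slope at most $C|z'|^{-n-s}$, and with slope at least $c|z'|^{-n-s}$ for $|\tau|\leq|z'|$.

Suppose $E\subset F=\{y_{n}\leq\varphi(y')\}$ and $x_{n}=\varphi(x')$. Integrating on vertical lines, and using that $\sgn(z_{n})K(z)$ is odd, we find
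\begin{equation}\label{graphH}
 H_{\delta}[E](x)=-\int_{|z'|>\delta}G\big(z',\varphi(x'+z')-\varphi(x')\big)\,dz'+2\int_{\{y\in F\setminus E:\,|y'-x'|>\delta\}}K(y-x)\,dy .
\end{equation}

The first lemma is the Euler--Lagrange inequality in the viscosity sense. Its proof is the calibration argument of Cabr\'e \cite{Cab}.

\begin{lem}\label{visc}
Let $E$ be a $\mu$-minimizer in a ball containing $x\in\partial E$, and let $A,\delta>0$. Suppose $\varphi\in C^{2}(B'_{2\delta}(x'))$, $|D^{2}\varphi|\leq A$, $\varphi(x')=x_{n}$, and $y_{n}\leq\varphi(y')$ for all $y\in E$ with $|y'-x'|<2\delta$. Then
\[
 H_{\delta}[E](x)\leq\mu+CA\delta^{1-s}.
\]
\end{lem}

\begin{proof}
Let $g(y)=y_{n}-\varphi(y')-A|y'-x'|^{2}$ and $S=\{y\in E:|y'-x'|<2\delta,\ g(y)>-t\}$. This set has positive measure, and shrinks to $x$ as $t\rightarrow0^{+}$. Take $t$ so small that $S$ lies in $B_{\delta/2}(x)$ and in the ball where $E$ is minimizing. For $0<\rho<\delta$ consider
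\[
 I_{\rho}=\int_{S}\int_{\{|z'|>\rho\}}\Big[(\chi_{E^{c}}-\chi_{E\setminus S})(y+z)+\chi_{S}(y+z)\sgn\big(g(y+z)-g(y)\big)\Big]K(z)\,dz\,dy .
\]
The second term in the bracket integrates to zero by antisymmetry. So \eqref{oneside} gives $\lim_{\rho\rightarrow0}I_{\rho}\leq\mu|S|$.

Fix $y\in S$. The region $|z'|>\delta$ contributes $H_{\delta}[E](y)$ to the inner integral. For $|z'|\leq\delta$ the bracket is at least $\sgn(g(y+z)-g(y))$, because $y+z\in E\setminus S$ implies $g(y+z)\leq-t<g(y)$. On each vertical line, this sign differs from the odd function $\sgn(\nabla g(y)\cdot z)$ on an interval of length at most $CA|z'|^{2}$. The region $\rho<|z'|\leq\delta$ thus contributes at least
\[
 -CA\int_{B'_{\delta}}|z'|^{2-n-s}dz'=-CA\delta^{1-s}.
\]
Hence the average of $H_{\delta}[E]$ over $S$ is at most $\mu+CA\delta^{1-s}$. Now let $t\rightarrow0$.
\end{proof}

The next lemma will rule out two sheets of $\partial E$ lying one above the other.

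\begin{lem}\label{gap}
There is a universal $\kappa\in(0,1/10)$ such that if $E$ is a $\kappa$-minimizer in $B_{4}$, $0\in\bar E$ and $E\subset\{x_{n}\leq\kappa(1+|x'|)\}$, then $\partial E$ has no point $y\in\bar B_{2}$ with $y_{n}\leq-1$.
\end{lem}

\begin{proof}
On $\bar E$, the function $x_{n}-4\kappa\sqrt{1+|x'|^{2}}$ equals $-4\kappa$ at the origin and is smaller than this when $|x'|\geq2$. So it has a maximum $m\geq-4\kappa$, attained at some $\bar x\in\partial E$ with $|\bar x'|<2$ and $0\leq\bar x_{n}\leq3\kappa$. The function $\varphi=m+4\kappa\sqrt{1+|x'|^{2}}$ is nonnegative and $4\kappa$-Lipschitz, satisfies $|D^{2}\varphi|\leq C\kappa$, and its graph touches $E$ from above at $\bar x$.

Suppose such a point $y$ exists, and take $\kappa\leq\mu_{0}$. By Lemma \ref{density}, $B_{1/2}(y)\setminus E$ has measure at least $c$, and it lies below the graph of $\varphi$. Fix a universal $\delta$ such that the cylinder $|x'-\bar x'|\leq\delta$ contains at most half of this set. Then \eqref{graphH} gives $H_{\delta}[E](\bar x)\geq c_{1}-C\kappa$, with $c_{1}>0$ independent of $\kappa$. Lemma \ref{visc} gives $H_{\delta}[E](\bar x)\leq C\kappa$. These are incompatible for small $\kappa$.
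\end{proof}

Now let $E$ be a $1$-minimizer which is $\eps$-flat in $B_{1}$, with $e=e_{n}$. Replace $E$ by $\{x_{n}<0\}$ outside $B_{1}$. By Lemma \ref{glue}, the new set is a $\mu_{1}$-minimizer in $B_{1/2}$ for a universal $\mu_{1}$. Define
\[
 v^{+}(x')=\max\{t:(x',t)\in\bar E\},\qquad v^{-}(x')=\min\{t:(x',t)\in\overline{E^{c}}\}.
\]
Then $v^{+}$ is upper semicontinuous, $v^{-}$ is lower semicontinuous, and both graphs lie in $\partial E$. Moreover
\[
 -\eps\leq v^{-}\leq v^{+}\leq\eps,\qquad\{x_{n}<v^{-}\}\subset E\subset\{x_{n}\leq v^{+}\}.
\]
We compare $v^{+}$ and $v^{-}$ by the method of Ishii and Lions \cite{IL}, splitting the integrals as in \cite{BCCI,BT}. A modulus of continuity relating the upper and lower boundaries of a set was used by Cameron \cite{Cam} for the fractional mean curvature flow.

\begin{lem}\label{lip}
If $\eps$ is below a universal constant, then $v^{+}(x)-v^{-}(y)\leq|x-y|$ for all $x,y\in B'_{1/8}$.
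\end{lem}

\begin{proof}
In this proof $x,y,z$ are points of $\RR^{n-1}$. Let $\theta=\min\{s,1-s\}/(4n)$. Let $\omega(t)=\frac{\kappa}{4}(t-t^{1+\theta})$ up to the point where this function is largest, and let $\omega$ be constant afterwards. Then $\omega$ is nondecreasing and $\kappa/4$-Lipschitz, and $\omega(t)\geq c\min\{t,1\}$. Let $\psi=\eps\psi_{0}$, where $\psi_{0}\geq0$ is smooth, vanishes on $B'_{1/8}$, and equals $2$ outside $B'_{1/4}$. It suffices to show that
\[
 \Psi(x,y)=v^{+}(x)-v^{-}(y)-\omega(|x-y|)-\psi(x)\leq0 .
\]
Suppose not. Wherever $\Psi>0$ we have $x\in B'_{1/4}$ and $|x-y|\leq C\eps$, so $\Psi$ attains a positive maximum at some $(x,y)$. Put $a=x-y$, $r=|a|\leq C\eps$, and $\ell=v^{+}(x)-v^{-}(y)\in(0,2\eps]$. Define
\[
 U(z)=v^{+}(x+z)-v^{+}(x),\qquad W(z)=v^{-}(y+z)-v^{-}(y),\qquad b(z)=\psi(x+z)-\psi(x).
\]
Comparing $\Psi(x,y)$ with its values at $(x+z,y)$, $(x,y+z)$ and $(x+z,y+z)$, we get
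\begin{equation}\label{three}
 U\leq\bar U:=\omega(|a+z|)-\omega(r)+b,\qquad W\geq\bar W:=\omega(r)-\omega(|a-z|),\qquad U-W\leq b .
\end{equation}
For small $\eps$, both $|\bar U|$ and $|\bar W|$ are at most $\kappa|z|$.

We claim that $r>\ell$. Translate $(x,v^{+}(x))$ to the origin and dilate by $1/\ell$. The resulting set satisfies the hypotheses of Lemma \ref{gap} if $\eps$ is small. The boundary point $(y,v^{-}(y))$ is sent to $(-a/\ell,-1)$, which therefore cannot lie in $\bar B_{2}$. This proves the claim.

In particular $r>0$ and $\psi(x)<\ell<r$. As $|\nabla\psi_{0}|^{2}\leq C\psi_{0}$, we have $|\nabla\psi(x)|\leq Cr^{1/2}$, and so
\begin{equation}\label{bbound}
 |b(z)|\leq Cr^{1/2}|z|+C\min\{|z|^{2},1\}.
\end{equation}

Let $\delta=r^{5/4}$, which is less than $r/8$ for small $\eps$. In $B'_{r/2}$ the Hessians of $\bar U$ and $\bar W$ are bounded by $C/r$. Apply Lemma \ref{visc} to $E$ at $(x,v^{+}(x))$, with the test function given by $\bar U$, and then use \eqref{graphH} with $\varphi=v^{+}$. Do the same for the set $-E^{c}$ at $-(y,v^{-}(y))$, using $\bar W$. Adding the two inequalities,
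\begin{equation}\label{lower}
 \int_{|z|>\delta}G(z,U(z))-G(z,W(z))\,dz\geq-2\mu_{1}-Cr^{-1}\delta^{1-s}\geq-C-Cr^{-s+(1-s)/4}.
\end{equation}

We now bound this integral from above. Write $z=z_{1}a/r+z^{\perp}$ with $z^{\perp}\perp a$, and let
\[
 \Gamma=\{z:r/4<|z|<r/2,\ |z^{\perp}|^{2}\leq c_{2}r^{\theta}|z|^{2}\}.
\]
For $z\in\Gamma$ we have $|a\pm z|\leq r\pm z_{1}+|z^{\perp}|^{2}/r$. Since $\omega''\leq-cr^{\theta-1}$ on $[r/2,3r/2]$, \eqref{bbound} gives
\[
 \bar U-\bar W=\omega(|a+z|)+\omega(|a-z|)-2\omega(r)+b\leq-cr^{\theta-1}z_{1}^{2}+\frac{2|z^{\perp}|^{2}}{r}+Cr^{3/2}\leq-cr^{1+\theta},
\]
once we fix $c_{2}$ small and then take $\eps$ small. By \eqref{three} and the lower bound on the slope of $G$, on $\Gamma$ we have
\[
 G(z,U)-G(z,W)\leq G(z,\bar U)-G(z,\bar W)\leq-cr^{1+\theta-n-s}.
\]
As $|\Gamma|\geq cr^{n-1+\theta(n-2)/2}$, the integral over $\Gamma$ is at most $-cr^{-s+\theta n/2}$.

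Outside $\Gamma$ we use $U-W\leq b$ and the upper bound on the slope of $G$. By \eqref{bbound}, the rest of the integral is at most
\[
 C\int_{|z|>\delta}|b(z)||z|^{-n-s}dz\leq Cr^{1/2}\delta^{-s}+C\leq Cr^{-s+(1-s)/4}+C .
\]
Comparing with \eqref{lower} and multiplying by $r^{s}$, we arrive at $cr^{\theta n/2}\leq Cr^{s}+Cr^{(1-s)/4}$. But $\theta n/2$ is smaller than both $s$ and $(1-s)/4$, and $0<r\leq C\eps$. This is a contradiction for small $\eps$.
\end{proof}

It remains to pass from Lipschitz to $C^{1,\alpha}$. As in \cite{CCV}, the incremental quotients solve a linear equation in divergence form.

\begin{proof}[Proof of Theorem \ref{flat}]
By Lemma \ref{lip}, $v^{+}$ and $v^{-}$ agree in $B'_{1/8}$ and are $1$-Lipschitz there. Extend them to a $1$-Lipschitz function $v$ on $\RR^{n-1}$ with $|v|\leq\eps_{0}$. By Lemma \ref{glue}, the subgraph of $v$ is a $C$-minimizer in $B_{1/16}$.

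Let $\zeta$ be Lipschitz with compact support in $B'_{1/32}$, and let $E_{t}$ be the subgraph of $v_{t}=v+t\zeta$. For small $t$ these sets agree outside $B_{1/16}$. Let $P_{\delta}$ denote the perimeter in $B_{1/16}$ for the bounded, integrable kernel $K_{\delta}=K\chi_{\{|z'|>\delta\}}$. Expanding the square in $|\chi(x)-\chi(y)|=(\chi(x)-\chi(y))^{2}$, we find, with $\xi=\chi_{E_{t'}}-\chi_{E_{t}}$,
\[
 P_{\delta}(E_{t'})-P_{\delta}(E_{t})=\int\xi\,H_{\delta}[E_{t}]-\iint\xi(x)\xi(y)K_{\delta}(x-y)\,dx\,dy .
\]
The last term is $O(|t'-t|^{2})$. From now on $x,y\in\RR^{n-1}$. Using \eqref{graphH} and symmetrizing,
\[
 \frac{d}{dt}P_{\delta}(E_{t})=\frac12\iint_{|x-y|>\delta}G\big(x-y,v_{t}(x)-v_{t}(y)\big)(\zeta(x)-\zeta(y))\,dx\,dy .
\]
The integrand vanishes unless $x$ or $y$ lies in $B'_{1/32}$, and is bounded by a multiple of $\min\{|x-y|^{2},1\}|x-y|^{-n-s}$. So we may let $\delta\rightarrow0$, and the formula also holds for $\delta=0$. By \eqref{min}, the derivative at $t=0$ is at most $C\|\zeta\|_{L^{1}}$ in absolute value. Hence there is $f$ with $|f|\leq C$ such that, for all these $\zeta$,
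\begin{equation}\label{weak}
 \iint G\big(x-y,v(x)-v(y)\big)(\zeta(x)-\zeta(y))\,dx\,dy=\int f\zeta .
\end{equation}

For small $|h|$ let $w=(v(\cdot+h)-v)/|h|$, so that $|w|\leq1$ on $\RR^{n-1}$. Subtracting \eqref{weak} from its translate, we see that in $B'_{1/64}$ the function $w$ solves an equation as in Theorem \ref{DGN}, with $|g|\leq C/|h|$ and
\[
 k(x,y)=\frac{G(x-y,\tau_{1})-G(x-y,\tau_{0})}{\tau_{1}-\tau_{0}},\qquad\tau_{i}=v(x+ih)-v(y+ih).
\]
Where $\tau_{1}=\tau_{0}$ we set $k=|x-y|^{-n-s}$. This kernel is symmetric. Since $|\tau_{i}|\leq|x-y|$, it is comparable to $|x-y|^{-d-\sigma}$ with $d=n-1$ and $\sigma=1+s$.

Let $x\in B'_{1/128}$, and apply Theorem \ref{DGN} in the ball of radius $\rho=|h|^{1/(1+s)}$ about $x$. After rescaling, the right-hand side is bounded by $C\rho^{1+s}/|h|=C$. For $|h|$ below a universal constant we have $|h|<\rho/2$, and so $|w(x)-w(x-h)|\leq C(|h|/\rho)^{\alpha_{0}}$. In other words,
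\[
 |v(x+h)-2v(x)+v(x-h)|\leq C|h|^{1+\alpha},\qquad\alpha=\frac{\alpha_{0}s}{1+s}.
\]
As $v$ is bounded and continuous, this gives the $C^{1,\alpha}$ estimate in a smaller ball; see \cite[Chapter V, \S4]{St}.
\end{proof}

\section{Perturbative Argument}

Fix $\eps_{0}$ as in Theorem \ref{flat}, and write $p=n-2-s$ and $r_{k}=2^{-k}$. We first transfer Corollary \ref{count} to minimizers with arbitrary exterior data. Because the corollary bounds a sum over scales, one of the scales does better than the exponent $p$.

\begin{lem}\label{step}
There are a universal integer $m\geq2/(1-s)$ and universal $R\geq2$, $\mu_{2}\in(0,1)$ with the following property. If $E$ is a $\mu_{2}$-minimizer in $B_{R}$, then for some $k\in\{2,\ldots,m\}$ the set
\[
 Z_{k}=\{x\in\partial E\cap B_{1}:E\text{ is not }\eps_{0}\text{-flat in }B_{r_{k}}(x)\}
\]
can be covered by at most $\frac12r_{k}^{-p}$ balls of radius $r_{k}$.
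\end{lem}

\begin{proof}
Let $C_{1}$ be the constant of Corollary \ref{count} for $\eps=\eps_{0}/4$, and let $C_{2}$ be a number of unit balls sufficient to cover $B_{8}$. Fix $m\geq2/(1-s)$ with $m-1>2C_{1}C_{2}$.

Suppose no $R$ and $\mu_{2}$ work. Then there are counterexamples $E_{j}$ to which Lemma \ref{compact} applies; call the limit $E$. For $2\leq k\leq m$, let $X_{k}^{j}$ be a maximal subset of $Z_{k}(E_{j})$ whose points are at mutual distance at least $8r_{k}$. The balls of radius $8r_{k}$ about these points cover $Z_{k}(E_{j})$, so $\#X_{k}^{j}>r_{k}^{-p}/(2C_{2})$.

Along a subsequence, $X_{k}^{j}$ has constant cardinality and converges to a set $X_{k}\subset\partial E\cap\bar B_{1}$ with the same separation. Let $x\in X_{k}$ be the limit of $x_{j}\in X_{k}^{j}$. If $E$ were $\eps_{0}/4$-flat in $B_{2r_{k}}(x)$, then by Lemma \ref{compact}(ii) the set $E_{j}$ would be $\eps_{0}$-flat in $B_{r_{k}}(x_{j})$ for large $j$, which is false. So Corollary \ref{count} applies to the sets $X_{k}$. It gives $(m-1)/(2C_{2})\leq C_{1}$, a contradiction.
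\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Constants may now depend on $\mu$. Choose $r_{*}$ with $\mu r_{*}^{s}\leq\mu_{2}$ and $Rr_{*}\leq1/8$. After rescaling, Lemma \ref{step} then applies to every ball of radius at most $r_{*}$ which meets $B_{1/2}$. For $r\leq r_{*}$ define
\[
 \Sigma_{r}=\{x\in\partial E\cap B_{1/2}:E\text{ is not }\eps_{0}\text{-flat in }B_{\rho}(x)\text{ for any }\rho\in[r,r_{*}]\}.
\]
Let $\Sigma$ be the set of points of $\partial E\cap B_{1}$ near which $\partial E$ is not a $C^{1,\alpha}$ hypersurface. It is relatively closed, and Theorem \ref{flat} shows that $\Sigma\cap B_{1/2}\subset\Sigma_{r}$ for every $r$.

If $n=2$, then $\frac12r_{k}^{-p}<1$, so the set $Z_{k}$ in Lemma \ref{step} is empty. Hence $\Sigma_{r}=\emptyset$ for $r\leq2^{-m}r_{*}$, and $\Sigma\cap B_{1/2}=\emptyset$. Applying this in small balls about each point of $B_{1}$ gives $\Sigma=\emptyset$. In this case we put $q=0$.

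If $n\geq3$, put $\beta=1/m$ and $q=p-\beta>0$. Fix $r\leq r_{*}$, and start with a cover of $\Sigma_{r}$ by $C$ balls of radius $r_{*}$. Suppose the cover contains a ball $B$ of radius $\rho\geq2^{m}r$. Discard $B$ if it misses $\Sigma_{r}$. Otherwise apply Lemma \ref{step} to $B$. Since $r\leq r_{k}\rho\leq r_{*}$, the set $\Sigma_{r}\cap B$ lies in the rescaled $Z_{k}$. So we can replace $B$ by at most $\frac12r_{k}^{-p}$ balls of radius $r_{k}\rho$. We have
\[
 \tfrac12r_{k}^{-p}(r_{k}\rho)^{q}=\tfrac12\,2^{k/m}\rho^{q}\leq\rho^{q},
\]
so the sum of the $q$-th powers of the radii does not increase. After finitely many replacements all radii lie in $[r,2^{m}r)$, and there are then at most $Cr^{-q}$ balls. Thus, in every dimension,
\begin{equation}\label{Sigmar}
 \Sigma_{r}\ \text{ can be covered by }\ Cr^{-q}\ \text{ balls of radius }r .
\end{equation}
This proves \eqref{cover}.

Finally, if $x\in\Sigma_{2r}\setminus\Sigma_{r}$, then $E$ is $\eps_{0}$-flat in $B_{\rho}(x)$ for some $\rho\in[r,2r)$. Theorem \ref{flat} then gives $\cH^{n-1}(\partial E\cap B_{c_{0}r}(x))\leq Cr^{n-1}$. With \eqref{Sigmar}, we obtain
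\[
 \cH^{n-1}(\Sigma_{2r}\setminus\Sigma_{r})\leq Cr^{n-1-q}.
\]
As $q<n-1$, this can be summed over $r=2^{-j}r_{*}$, $j\geq1$. In the same way $\cH^{n-1}((\partial E\cap B_{1/2})\setminus\Sigma_{r_{*}})\leq C$, while $\bigcap_{r}\Sigma_{r}$ is $\cH^{n-1}$-null by \eqref{Sigmar}. This proves \eqref{area}.
\end{proof}

\section{Applications}

Since Theorem \ref{thm2} allows any $\mu$, only the behavior of the kernel near the origin matters. This covers truncated and exponentially damped kernels, as well as bounded forcing.

\begin{cor}
Let $K\geq0$ be even, satisfy \eqref{ker} for $|z|<1$, and be integrable outside $B_{1}$. Let $f\in L^{\infty}(B_{1})$, and let $E$ minimize $P(E,B_{1})+\int_{E\cap B_{1}}f$ among sets with given values outside $B_{1}$. Then the conclusions of Theorem \ref{thm2} hold, with $C$ depending on $\|f\|_{L^{\infty}}$ and $\|K\|_{L^{1}(B_{1}^{c})}$ in place of $\mu$.
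\end{cor}

\begin{proof}
Replace $K$ by $\lambda|z|^{-n-s}$ outside $B_{1}$. This changes $P(F,B_{1})-P(E,B_{1})$ by at most $(\|K\|_{L^{1}(B_{1}^{c})}+C)|E\triangle F|$. So $E$ is a $\mu$-minimizer for the new kernel, with $\mu=\|f\|_{L^{\infty}}+\|K\|_{L^{1}(B_{1}^{c})}+C$.
\end{proof}

Next we consider the isoperimetric problem for the anisotropic fractional perimeters of \cite{L}. Write $P(E)=L(E,E^{c})$.

\begin{cor}
Let $K\in\cK$ be homogeneous of degree $-n-s$, for instance $K(z)=\|z\|^{-n-s}$ for any norm. Let $E$ minimize $P$ among sets of a given positive, finite measure. Then $\partial E$ is compact and $\cH^{n-1}(\partial E)<\infty$. If $n=2$, then $\partial E$ is a finite union of disjoint closed $C^{1,\alpha}$ curves. If $n\geq3$, it is a $C^{1,\alpha}$ hypersurface outside a closed set of dimension at most $n-2-s-\beta$.
\end{cor}

\begin{proof}
By homogeneity, every $F$ of finite measure satisfies
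\[
 P(F)\geq P(E)\Big(\frac{|F|}{|E|}\Big)^{1-s/n}\geq P(E)\min\Big\{\frac{|F|}{|E|},1\Big\}\geq P(E)-\frac{P(E)}{|E|}|E\triangle F| .
\]
So $E$ is a $\mu$-minimizer in every ball, with $\mu=P(E)/|E|$. As $|E|<\infty$, Lemma \ref{density} shows that $\partial E$ is bounded. Now apply Theorem \ref{thm2} in finitely many balls.
\end{proof}

In particular, planar isoperimetric sets for a crystalline norm have no corners when $s\in(0,1)$, although Wulff shapes for local crystalline perimeters are polygons.

\end{document}
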